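\documentclass{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\RR}{\mathbf R}
\newcommand{\MM}{\mathsf M}
\newcommand{\HH}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\proet}{\mathrm{proet}}
\newcommand{\pH}{{}^{\mathfrak p}\!H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\dlog}{dlog}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
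\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Log canonical affinoids are sousperfectoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a normal $\Q$-Gorenstein affinoid algebra over a $p$-adic field is sousperfectoid if and only if it is log canonical. The prime $p$ is arbitrary, and the algebra need not come from an algebraic variety.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$ and a complete discretely valued extension $K$ of $\Q_p$ with perfect residue field. Following Hansen and Kedlaya (\cite{HK}, see also \cite[\S6.3]{SW}), a Banach $K$-algebra $A$ is called \emph{sousperfectoid} if some continuous ring map $A\to B$ to a perfectoid Tate ring has a continuous $A$-linear retraction. We show that for affinoid algebras this property is governed by birational geometry.

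\begin{theorem}[Theorems \ref{thm:lc-implies} and \ref{thm:converse}]\label{thm:intro}
Let $A$ be a normal affinoid $K$-algebra.
\begin{enumerate}[(i)]
\item If $A$ is of log canonical type, then $A$ is sousperfectoid.
\item If $A$ is $\Q$-Gorenstein and sousperfectoid, then $A$ is log canonical.
\end{enumerate}
\end{theorem}

Here, $A$ is \emph{of log canonical type} if for every maximal ideal $\mm$ there is an effective $\Q$-divisor $\Delta$ such that $(\Spec A_\mm,\Delta)$ is a log canonical pair. The perfectoid ring in (i) is explicit. Choose a surjection $K\langle x_1,\dots,x_n\rangle\to A$, extend scalars to a completed algebraic closure of $K$, adjoin all $p$-power roots of the units $1+px_i$, and complete for the spectral norm. We call the result $A_\infty$ (Definition \ref{def:tower}).

Smooth rigid spaces are locally sousperfectoid, and sousperfectoid affinoids are seminormal (\cite{HK}). Singular examples arise from quotients by finite groups, from toric charts (cf.\ \cite{INS}), and from special integral models (\cite{pure}). To our knowledge, the problem of deciding which singularities can occur had remained open, even for isolated hypersurface singularities. It is the $p$-adic form of a well-known problem in characteristic $p$. There, Hara and Watanabe proved that normal $\Q$-Gorenstein $F$-pure rings are log canonical (\cite{HW}). The converse is expected after reduction modulo a dense set of primes, and is tied to the weak ordinarity conjecture (\cite{MS}, \cite{BST}). Theorem \ref{thm:intro} needs no ordinarity and holds at every prime.

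The closest earlier results are due to Bhatt, Ma, Patakfalvi, Schwede, Tucker, Waldron and Witaszek. In \cite[Theorem C]{pure} they show that if a normal $\Q$-Gorenstein local ring $R$ of mixed characteristic is pure in a perfectoid ring, then $R[1/p]$ is log canonical. This was strengthened and extended to pairs in \cite{pairs}. Part (ii) of Theorem \ref{thm:intro} is a variant of that implication, and our proof follows a similar route. In the opposite direction, \cite{test} shows that for rings of finite type over a discrete valuation ring, the test ideal defined by all finite covers becomes the multiplier ideal after inverting $p$. This gives splittings up to a power of $p$ for klt generic fibres, but by the same theorem the tower of all finite covers cannot reach beyond the klt case. Our main contribution is therefore part (i). In integral terms it is a converse of \cite[Theorem C(b)]{pure} up to a power of $p$:

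\begin{corollary}[Corollary \ref{cor:integral}]
Let $R$ be a flat $\OO_K$-algebra, topologically of finite type, such that $R[1/p]$ is normal and $\Q$-Gorenstein. Then $R[1/p]$ is log canonical if and only if there are a perfectoid $R$-algebra $P$ and an $R$-linear map $P\to R$ sending $1$ to a power of $p$.
\end{corollary}

We can also measure the failure of splitting, with no hypothesis on the canonical divisor. For a finite $A$-module $M$ consider the submodule
\[
\sigma(M):=\{\varphi(1)\mid \varphi\colon A_\infty\to M\text{ continuous and $A$-linear}\}\subseteq M .
\]

\begin{theorem}[Theorem \ref{thm:omega}]\label{thm:intro-omega}
Let $A$ be a normal affinoid domain over $K$ with canonical module $\omega_A$. Let $Y\to\Spec A$ be a log resolution which is an isomorphism over the regular locus, with reduced exceptional divisor $E$. Then $\sigma(\omega_A)=H^0(Y,\omega_Y(E))$.
\end{theorem}

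The module on the right is the one by which Kov\'acs, Schwede and Smith characterize normal Cohen--Macaulay Du Bois singularities (\cite{KSS}). For invertible $\omega_A$, Theorem \ref{thm:intro-omega} is a $p$-adic counterpart of the conjectural comparison of non-$F$-pure ideals with maximal non-lc ideals in \cite{FST}.

Let us outline the argument, and with it the contents of the paper. Both theorems rest on the following statement, in which $Y$ may have any dimension.

\begin{theorem}[Theorem \ref{thm:functionals}]\label{thm:intro-functionals}
Let $A$ be a reduced affinoid $K$-algebra, $Y$ a regular scheme projective over $A$, and $E\subseteq Y$ a simple normal crossing divisor. Then $\sigma(M)=M$ for $M=H^i(Y,\omega_Y(E))$ and every $i\geq0$.
\end{theorem}

Over each finite layer of $A_\infty$, the required maps are supplied by traces. The difficulty is to bound the denominators independently of the layer. In Section \ref{sec:cohomology} we obtain such a bound for the cohomology of $N\otimes\OO^+$ whenever $N$ is a constructible complex satisfying the support condition of a perverse sheaf (Proposition \ref{prop:extension}). The reason is a bound on cohomological dimension which holds uniformly modulo all powers of $p$, and hence survives completion.

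Logarithmic forms occur in the cohomology of such a tensor product, where $N$ is the direct image of the constant sheaf on $Y\setminus E$. This complex usually violates the support condition, so we replace it by a perverse truncation. In Section \ref{sec:perverse} we show that no logarithmic form is lost in doing so: the obstructions carry strictly positive Tate twists, by the relative hard Lefschetz theorem (Proposition \ref{prop:twists}). As $A$ need not be algebraizable, the perverse sheaves live on a model provided by Popescu's theorem. We have to check that the support condition survives the non-flat pullback from this model (Proposition \ref{prop:supports}). Section \ref{sec:splittings} assembles the proofs.

The functor $N\mapsto R\Gamma(N\otimes\OO^+)$ is a form of the $p$-adic Riemann--Hilbert functor of Bhatt and Lurie. The idea of using its perverse exactness to control infinitely many covers at once comes from \cite{BhattCM} and \cite{test}. We need only right exactness, which is available from \cite{Zav}, and we use no comparison with Hodge modules.

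We do not treat non-normal algebras, and we do not decide whether sousperfectoid implies log canonical type without the $\Q$-Gorenstein hypothesis. The method gives no control of the power of $p$ in the corollary, so it does not prove the conjectures in characteristic $p$ mentioned above.

\subsection{Notations and conventions}

We write $C$ for the completion of an algebraic closure $\overline K$, and $G=\mathrm{Gal}(\overline K/K)$. Almost mathematics refers to the maximal ideal $\mm_C\subseteq\OO_C$. For a finite module $M$ over an affinoid $K$-algebra $A$ we set $M_C=M\widehat\otimes_KC=M\otimes_AA_C$. This functor is exact. If $A$ is reduced then so is $A_C$, and hence $A_C^\circ$ is bounded.

If $Z$ is a proper $A$-scheme, then $Z^\an$ is the associated adic space and $Z_C$ is its base change to $C$. Differentials are continuous differentials over $K$. If $Z$ is regular of pure dimension $e$, then $Z^\an$ is smooth and $\omega_Z:=\Omega^e_Z$. For a normal affinoid domain $A$ with regular locus $U$ we have $\omega_A=H^0(U,\omega_U)$. We use GAGA and flat base change without comment. Affinoid algebras are excellent, so projective log resolutions exist by \cite{Tem12}, \cite{Tem18}. We refer to \cite[Chapter 2]{Kol} for singularities of pairs on excellent schemes.

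For $S$ of finite type over a field of characteristic $0$ we set $D^b_c(S,\Q_p)=D^b_c(S,\Z_p)\otimes\Q$. The quotient $F/p^m$ of a complex is derived.

\section{Cohomology of $\OO^+$ with constructible coefficients}\label{sec:cohomology}

This section contains the $p$-adic input. Throughout, $A$ is a reduced affinoid $K$-algebra with a fixed surjection
\[
T:=K\langle x_1,\dots,x_n\rangle\to A,
\]
and $X:=\Spec A$. We also fix a $K$-morphism $X\to S$ to a separated $K$-scheme of finite type.

\subsection{The functor $\RR$}

We use the pro-\'etale site of \cite{Sch13a}. On it, $\OO^+$ is the uncompleted sheaf pulled back from the \'etale site. This sheaf is flat over $\Z$.

\begin{definition}
Let $\mathcal Z\to S$ be proper and $Z=\mathcal Z\times_SX$. For $F\in D^b_c(\mathcal Z,\Z_p)$ we set
\[
\widehat F:=R\varprojlim_m\,(F/p^m\otimes_\Z\OO^+)\in D(Z_{C,\proet},\OO^+),
\]
where the pullback from $\mathcal Z_\et$ is suppressed. For $F\in D^b_c(S,\Z_p)$ we set
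\[
\RR(F):=R\Gamma(X_{C,\proet},\widehat F),\qquad \RR_\Q(F):=\RR(F)[1/p].
\]
\end{definition}

The functor $\RR$ is exact, and each $H^i\RR(F)$ is a derived $p$-complete $A_C^\circ$-module with a semilinear action of $G$. The functor $\RR_\Q$ is defined on $D^b_c(S,\Q_p)$. If the action of $G$ is forgotten, it factors through $D^b_c(S_{\overline K},\Q_p)$. For $F=\Z_p$ we have $\widehat F[1/p]=\widehat\OO$ by \cite[Lemma 4.10]{Sch13a}.

We recall three results.

\begin{theorem}\label{thm:recall}\leavevmode
\begin{enumerate}[(i)]
\item \textup{(\cite[Theorem 3.13]{Sch13b})} Let $V$ be a proper scheme over a complete algebraically closed extension $C'$ of $\Q_p$, and let $F$ be a constructible $\F_p$-sheaf on $V$. Then
\[
H^i(V_\et,F)\otimes\OO_{C'}/p\to H^i(V^\an_\et,F\otimes\OO^+/p)
\]
is an almost isomorphism for all $i$.
\item \textup{(\cite[Proposition 3.23, Lemma 3.24]{Sch13b})} Let $V$ be a smooth rigid space over $C$, and let $\nu$ be the projection from its pro-\'etale site to its analytic site. There are canonical isomorphisms $R^a\nu_*\widehat\OO\cong\Omega^a_V(-a)$, compatible with products. Under them the Kummer class $[u]\in H^1(V,\Z_p(1))$ of a unit $u$ maps to $\dlog u$.
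\item \textup{(\cite[\S1.2 and Chapter 6]{Zav})} Let $W$ be an affinoid rigid space over $C$ of dimension at most $w$, and let $F$ be a Zariski-constructible $\F_p$-sheaf on $W$. Then $H^i(W_\et,F\otimes\OO^+/p)$ is almost zero for $i>w$.
\end{enumerate}
\end{theorem}

The stalk of $\OO^+/p$ at a geometric point $\Spa(C',C'^+)$ is $C'^+/p$. In particular, the formation of $\OO^+/p$ commutes with restriction to Zariski closed subspaces. Thus (iii) also holds for Zariski-constructible $p$-power torsion sheaves on any affinoid, provided that their support has dimension at most $w$.

\begin{lemma}\label{lem:primitive}
Let $g\colon\mathcal Z\to S$ be proper, $Z=\mathcal Z\times_SX$, and $F\in D^b_c(\mathcal Z,\Z_p)$. Then the natural map $\RR(Rg_*F)\to R\Gamma(Z_{C,\proet},\widehat F)$ is an almost isomorphism.
\end{lemma}
\begin{proof}
It suffices to prove this modulo each $p^m$. By d\'evissage we may take $F$ to be a constructible $\F_p$-sheaf, and we may compute on \'etale sites by \cite[Corollary 3.17]{Sch13a}. We check that
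\[
Rg_*F\otimes\OO^+/p\to Rg_{C,*}(F\otimes\OO^+/p)
\]
is an almost isomorphism at every geometric point $x=\Spa(C',C'^+)$ of $X_C$. By proper base change, the stalk of the source is $R\Gamma(\mathcal Z_{C'},F)\otimes C'^+/p$. By \cite[Proposition 2.6.1]{Hub}, the stalk of the target is the cohomology of $F\otimes\OO^+/p$ on the fibre over $x$. All specialization maps between stalks of $F\otimes\OO^+/p$ are almost isomorphisms, so we may replace $C'^+$ by $\OO_{C'}$. Now Theorem \ref{thm:recall}(i) applies.
\end{proof}

The following observation will give continuity.

\begin{lemma}\label{lem:bounded}
Let $H$ be a derived $p$-complete $A_C^\circ$-module such that $H[1/p]$ is finite over $A_C$. Then every $A_C^\circ$-linear map from $H$ to a finite $A_C$-module has bounded image.
\end{lemma}
\begin{proof}
Choose a map $(A_C^\circ)^r\to H$ which becomes surjective after inverting $p$. Its cokernel is derived $p$-complete and $p$-power torsion. By \cite{BhattTors} it is killed by a single power of $p$. The claim follows because $A_C^\circ$ is bounded.
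\end{proof}

\subsection{Extension along the Kummer tower}

\begin{definition}\label{def:tower}
For $r\geq0$ let $q_r\colon X_r\to X_C$ be the finite \'etale cover obtained by adjoining $p^r$-th roots of $1+px_1,\dots,1+px_n$. We set
\[
A_\infty^+:=\bigl(\varinjlim_r\OO^+(X_r)\bigr)^\wedge_p,\qquad A_\infty:=A_\infty^+[1/p].
\]
\end{definition}

The functions $1+px_i$ identify $X_C$ with a Zariski closed subspace of a rational subset of the torus. The tower $(X_r)_r$ is pulled back from the standard perfectoid tower of the torus. Hence $A_\infty$ is a perfectoid Tate ring (\cite[Lemma II.2.2]{Sch15}, see also \cite[\S5.3]{DLLZ}).

\begin{definition}
A complex $N\in D^b_c(S,\Q_p)$ satisfies the \emph{support condition} if for every $j\in\Z$ the pullback of $\HH^j(N)$ to $X$ has support of dimension at most $-j$.
\end{definition}

This condition is stable under extensions and under the shifts $[k]$ with $k\geq0$.

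\begin{proposition}\label{prop:extension}
Let $N\in D^b_c(S,\Z_p)$, and assume that $N\otimes\Q$ satisfies the support condition. Then there is $c\geq0$ such that for every $\xi\in H^0\RR(N)$, some $A_C^\circ$-linear map $A_\infty^+\to H^0\RR(N)$ sends $1$ to $p^c\xi$.
\end{proposition}
\begin{proof}
On $X_{C,\proet}$ put $\mathcal C_r:=q_{r,*}\Z$ and $\mathcal C:=\varinjlim_r\mathcal C_r$. The quotient $\mathcal C_r/\Z$ is a local system of finite free $\Z$-modules. Let $L_r$ be its dual. The maps $L_{r+1}\to L_r$ are surjective, and for any $F\in D^b_c(S,\Z_p)$ we have
\[
R\Hom(\mathcal C/\Z,\widehat F)=R\varprojlim_rD_r,\qquad D_r:=R\Gamma(X_C,L_r\otimes F/p^r\otimes\OO^+).
\]
We claim:
\begin{itemize}
\item[($*$)] The group $\Ext^1(\mathcal C/\Z,\widehat N)$ is killed by a power of $p$.
\end{itemize}
The complex $N$ is a finite iterated extension of complexes $F[-j]$, where $F$ is the torsion subsheaf or the torsion-free quotient of $\HH^j(N)$. It suffices to prove ($*$) for these. In the first case $F$ itself is killed by a power of $p$.

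In the second case each $F/p^r$ is a sheaf, and its support on $X$ has dimension at most $w:=-j$. The maps $L_{r+1}\otimes F/p^{r+1}\to L_r\otimes F/p^r$ are surjective, and their kernels are again Zariski-constructible with support of dimension at most $w$. By Theorem \ref{thm:recall}(iii), $H^a(D_r)$ is almost zero for $a>w$, and $H^w(D_{r+1})\to H^w(D_r)$ is almost surjective. The tower $(\mm_C\otimes_{\OO_C}H^w(D_r))_r$ therefore has surjective transition maps, so $\varprojlim^1_rH^w(D_r)$ is almost zero. It follows that
\[
\Ext^1(\mathcal C/\Z,\widehat F[-j])=H^{w+1}(R\varprojlim_rD_r)
\]
is almost zero. This proves ($*$).

Choose $c$ such that $p^c$ kills the group in ($*$), and view $\xi$ as a morphism $\Z\to\widehat N$. Then $p^c\xi$ extends to a morphism $\mathcal C\to\widehat N$, that is, to an $\OO^+$-linear morphism $\mathcal C\otimes\OO^+\to\widehat N$. Since $H^0(X_C,\mathcal C_r\otimes\OO^+)=\OO^+(X_r)$, we obtain an $A_C^\circ$-linear map
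\[
\varinjlim_r\OO^+(X_r)\to H^0\RR(N),\qquad 1\mapsto p^c\xi .
\]
The source is $p$-torsion-free and the target is derived $p$-complete, so this map extends to $A_\infty^+$.
\end{proof}

\subsection{Positive Tate twists}

\begin{definition}
Let $\MM$ be the abelian category of $A_C$-modules with a semilinear action of $G$; no continuity is imposed. For $k\in\Z$, let $\MM_{\geq k}\subseteq\MM$ be the Serre subcategory generated by the objects $M_C(j)$, where $M$ is a finite $A$-module and $j\geq k$.
\end{definition}

Twisting by $(l)$ carries $\MM_{\geq k}$ to $\MM_{\geq k+l}$.

\begin{lemma}\label{lem:twist}
If $\mm\subseteq A$ is a maximal ideal, then $(A/\mm)_C$ does not lie in $\MM_{\geq1}$.
\end{lemma}
\begin{proof}
The ring $\Lambda:=(A/\mm)\otimes_KC$ is a product of copies of $C$ which $G$ permutes transitively. Hence $\Lambda$ is a simple object of $\MM$. If it lies in $\MM_{\geq1}$, then it is a subquotient $V/V'$ of some $M_C(j)$ with $j\geq1$. We have $\mm V\subseteq V'$. By the Artin--Rees lemma over $A_C$, we get $V\cap\mm^tM_C(j)\subseteq V'$ for large $t$. So $\Lambda$ is a subquotient of $(M/\mm^tM)_C(j)$, all of whose simple constituents are isomorphic to $\Lambda(j)$. But $\Lambda^G\neq0$, whereas $\Lambda(j)^G=(A/\mm)\otimes_KC(j)^G=0$ by \cite[Theorem 2]{Tate}.
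\end{proof}

\section{Logarithmic forms and perverse sheaves}\label{sec:perverse}

In this section we relate logarithmic forms to complexes satisfying the support condition. We keep $T\to A$ and $X$ as before. Let $Y$ be a regular scheme of pure dimension $e$, projective over $X$, and let $E=\bigcup_{i\in J}E_i$ be a simple normal crossing divisor on $Y$. For $I\subseteq J$ we put $E_I=\bigcap_{i\in I}E_i$ and $e_I=e-|I|$, so that $E_\emptyset=Y$.

\subsection{Algebraic models}

\begin{lemma}\label{lem:model}
There are a smooth irreducible $K$-variety $S$, a $K$-morphism $\Phi\colon\Spec T\to S$, a smooth closed subscheme $\mathcal Y\subseteq\mathbb P^h_S$, and a simple normal crossing divisor $\mathcal E=\bigcup_{i\in J}\mathcal E_i$ on $\mathcal Y$ with the following properties.
\begin{enumerate}[(i)]
\item The pullback of $(\mathcal Y,(\mathcal E_i)_i)$ along $\Phi$ is $(Y,(E_i)_i)$.
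\item Each non-empty $\mathcal E_I$ has pure dimension $e_I+\rho$, where $\rho:=\dim S-n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $Y$ in $\mathbb P^h_T$, with codimension $c_0=n+h-e$. On the members of a finite affine cover of $\mathbb P^h_T$, the subscheme $Y$ is cut out by $c_0$ equations $f_1,\dots,f_{c_0}$, and $E_i$ by one further equation $t_i$. By Popescu's theorem (\cite{Pop}), the regular $K$-algebra $T$ is a filtered colimit of smooth $K$-algebras. All of these data therefore descend to a smooth affine $S$, which we may take to be irreducible.

Let $z'\in\mathcal E_I$ lie over a point of $\Phi(\Spec T)$. Then $z'$ is the image of some $z\in E_I$. The elements $f_1,\dots,f_{c_0}$ and $t_i$, $i\in I$, are linearly independent in the cotangent space $\mm_z/\mm_z^2$ of $\mathbb P^h_T$. Hence they are linearly independent in the cotangent space $\mm_{z'}/\mm_{z'}^2$ of $\mathbb P^h_S$. So $\mathcal E_I$ is smooth of codimension $c_0+|I|$ at $z'$. The locus in $\mathcal E_I$ where this fails is closed. Its image in $S$ is closed and misses $\Phi(\Spec T)$, and we remove these images from $S$.
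\end{proof}

We fix such a model, and apply Section \ref{sec:cohomology} to $X\subseteq\Spec T\to S$. Note that $\mathcal E_I\times_SX=E_I$. We write $f_I\colon\mathcal E_I\to S$ for the projections, and $f=f_\emptyset$.

\subsection{Perverse constituents}

We shift the perverse $t$-structure on $S$ so that it matches dimensions on $\Spec T$. From now on $Q\in D^b_c(S,\Q_p)$ is called \emph{perverse} if $Q[\rho]$ is perverse in the usual sense. The symbols $\pH^l$ and ${}^{\mathfrak p}\tau$ refer to this $t$-structure.

\begin{definition}
For $I\subseteq J$ and $l\in\Z$ we set
\[
P_I:=Rf_{I,*}\Q_p(e_I)[e_I],\qquad P_I^l:=\pH^l(P_I).
\]
Let $\mathsf P$ be the Serre subcategory of perverse sheaves on $S$ generated by all $P_I^l$.
\end{definition}

The decomposition theorem and the relative hard Lefschetz theorem (\cite[6.2.5, 6.2.10]{BBD}) give the following facts.
\begin{itemize}
\item[(D)] Over $\overline K$ we have $P_I\cong\bigoplus_lP_I^l[-l]$, and each $P_I^l$ is semisimple.
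\item[(L)] For $l\geq0$, the class $c_1(\OO(1))^l$ induces an isomorphism $P_I^{-l}\cong P_I^l(l)$, defined over $K$.
\end{itemize}

\begin{proposition}\label{prop:twists}
If $Q\in\mathsf P$ and $k\in\Z$, then $H^{-k}\RR_\Q(Q)\in\MM_{\geq k}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:primitive} we have
\[
H^j\RR_\Q(P_I)=H^{j+e_I}(E_{I,C},\widehat\OO)(e_I).
\]
By Theorem \ref{thm:recall}(ii), this is an iterated extension of subquotients of the modules $H^b(E_I,\Omega^a)_C(e_I-a)$ with $a+b=j+e_I$. Since $e_I-a=b-j\geq-j$, it lies in $\MM_{\geq-j}$.

The spectral sequence of the perverse filtration on $P_I$ is $G$-equivariant, and it degenerates by (D). Thus $H^{-k}\RR_\Q(P_I^l)$ is a subquotient of $H^{l-k}\RR_\Q(P_I)$ in $\MM$, and so
\[
H^{-k}\RR_\Q(P_I^l)\in\MM_{\geq k-l}.
\]
This proves the assertion for $P_I^l$ if $l\leq0$. If $l>0$, then (L) gives
\[
H^{-k}\RR_\Q(P_I^l)\cong H^{-k}\RR_\Q(P_I^{-l})(-l)\in\MM_{\geq k+l}(-l)=\MM_{\geq k}.
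\]

Next let $Q=Q_1/Q_2$ with $Q_2\subseteq Q_1\subseteq P_I^l$. By (D), the maps $Q_1\to P_I^l$ and $Q_1\to Q$ split over $\overline K$. The $G$-equivariant maps which they induce on $H^{-k}\RR_\Q$ are therefore injective and surjective, respectively. So the assertion holds for $Q$. Finally, it is stable under extensions.
\end{proof}

The morphism $\Phi$ need not be flat, so the next statement is not formal. It holds because $\Phi$ is transversal to all $f_I$.

\begin{proposition}\label{prop:supports}
Every $Q\in\mathsf P$ satisfies the support condition.
\end{proposition}
\begin{proof}
We may assume that $Q$ is a subquotient of some $P_I^l$. By (D), a shift of $Q$ is then a direct summand of $Rf_{I,*}\Q_p$ over $\overline K$. Let $y\in\Spec T$ be a point of height $c$, so that its closure has dimension $n-c$. We have to show that the stalk of $Q$ at $\Phi(y)$ vanishes in degrees greater than $c-n$.

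Let $\kappa\supseteq\overline K$ be an algebraic closure of $\kappa(y)$. Choose an isomorphism of $K$-algebras $\widehat T_y\cong\kappa(y)[[s_1,\dots,s_c]]$, and put $\Lambda=\kappa[[s_1,\dots,s_c]]$. Then $\Phi$ induces a $\kappa$-morphism $\Spec\Lambda\to S_\kappa$. Let $s\in S(\kappa)$ be the image of the closed point, and let $V\subseteq T_sS_\kappa$ be the image of the tangent map. We have $\dim V\leq c$.

The ring map $T\to\Lambda$ is regular. Hence $\mathcal E_I\times_S\Spec\Lambda$ is regular, and its codimension in $\mathbb P^h_\Lambda$ equals that of $\mathcal E_I$ in $\mathbb P^h_S$. Let $z\in\mathcal E_I(\kappa)$ lie over $s$. The differentials of the local equations of $\mathcal E_I$ at $z$ are therefore still linearly independent on $V\oplus T_z\mathbb P^h_\kappa$. Equivalently,
\begin{equation}\label{eq:transversal}
df_I(T_z\mathcal E_{I,\kappa})+V=T_sS_\kappa .
\end{equation}

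Put $k=\dim S-\dim V$. Choose functions $g_1,\dots,g_k$ near $s$ which vanish at $s$ and whose differentials cut out $V$. The map $g=(g_1,\dots,g_k)$ to $\mathbb A^k_\kappa$ is smooth at $s$. By \eqref{eq:transversal}, $g\circ f_I$ is smooth along $f_I^{-1}(s)$. As $f_I$ is proper, we may shrink $S_\kappa$ around $s$ so that both maps are smooth everywhere.

By smooth and proper base change, $Rf_{I,*}\Q_p$ has no vanishing cycles with respect to $g_1$, and so neither has $Q$. Thus the restriction of $Q$ to $\{g_1=0\}$ is its complex of nearby cycles. By the $t$-exactness of nearby cycles (\cite[\S4.4]{BBD}), the restriction of $Q[\rho-1]$ to $\{g_1=0\}$ is perverse in the usual sense. Up to shift, it is again a summand of the direct image of the constant sheaf, so we can repeat the argument with $g_2,\dots,g_k$.

We conclude that the restriction of $Q[\rho-k]$ to $g^{-1}(0)$ is perverse in the usual sense. In particular, its stalk at $s$ vanishes in positive degrees. Hence $Q_s$ vanishes in degrees greater than $\rho-k=\dim V-n$, and $\dim V-n\leq c-n$.
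\end{proof}

\subsection{Logarithmic forms}

Let $j\colon\mathcal Y\setminus\mathcal E\to\mathcal Y$ be the inclusion. We set
\[
\mathcal K:=Rj_*\Z_p(e)[e],\qquad \mathcal K_b:=(\tau_{\leq b}Rj_*\Z_p)(e)[e],\qquad \mathcal D:=Rf_*\mathcal K .
\]
By cohomological purity, the $\mathcal K_b$ form a finite filtration of $\mathcal K$ with graded pieces
\begin{equation}\label{eq:graded}
\mathrm{gr}_b\mathcal K=\bigoplus_{|I|=b}\Z_{p,\mathcal E_I}(e_I)[e_I].
\end{equation}
Thus $\mathcal D\otimes\Q$ is an iterated extension of the $P_I$. In particular, all its perverse cohomology sheaves lie in $\mathsf P$.

\begin{proposition}\label{prop:forms}
For each $i$, the $A_C$-module $H^i\RR_\Q(\mathcal D)$ is finite, and there is a morphism
\[
\gamma\colon H^i\RR_\Q(\mathcal D)\to H^i(Y,\omega_Y(E))_C
\]
in $\MM$ whose cokernel lies in $\MM_{\geq1}$.
\end{proposition}
\begin{proof}
On the analytic site of $Y_C$, consider the complexes of $\OO$-modules
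\[
\mathcal F:=R\nu_*\widehat{\mathcal K}[1/p],\qquad \mathcal F_b:=R\nu_*\widehat{\mathcal K_b}[1/p],\qquad \mathcal G_b:=\mathrm{cone}(\mathcal F_{b-1}\to\mathcal F_b).
\]
Lemma \ref{lem:primitive} gives $\RR_\Q(\mathcal D)=R\Gamma(Y_C,\mathcal F)$. By \eqref{eq:graded} and Theorem \ref{thm:recall}(ii), all these complexes lie in degrees $\leq0$, and
\begin{equation}\label{eq:Gb}
\HH^{-k}(\mathcal G_b)=\bigoplus_{|I|=b}\Omega^{e_I-k}_{E_{I,C}}(k).
\end{equation}
Away from $E$ we have $\HH^0(\mathcal F_b)=\omega_{Y_C}$ for all $b\geq0$. Restriction therefore gives compatible maps $r_b$ from $\HH^0(\mathcal F_b)$ to the direct image of the canonical sheaf of $Y_C\setminus E_C$. Inside this direct image let
\[
W_b:=\sum_{|I|\leq b}\omega_{Y_C}\Bigl(\sum_{a\in I}E_a\Bigr)\subseteq\omega_{Y_C}(E).
\]
Residues identify $W_b/W_{b-1}$ with $\bigoplus_{|I|=b}\omega_{E_{I,C}}=\HH^0(\mathcal G_b)$. We claim:
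\begin{itemize}
\item[($*$)] The map $r_b$ is an isomorphism from $\HH^0(\mathcal F_b)$ onto $W_b$.
\end{itemize}

We use induction on $b$, starting from $\mathcal F_{-1}=0$ and $W_{-1}=0$. Since $r_{b-1}$ is injective and factors through $r_b$, the sequence
\begin{equation}\label{eq:ses}
0\to\HH^0(\mathcal F_{b-1})\to\HH^0(\mathcal F_b)\to\HH^0(\mathcal G_b)\to0
\end{equation}
is exact. Work locally, and let $t_a$ be an equation of $\mathcal E_a$ on $\mathcal Y$. For $|I|=b$, the cup product of the Kummer classes $[t_a]$, $a\in I$, is a class of degree $b$ with coefficients in $\tau_{\leq b}Rj_*\Z_p(b)$. Its image in $R^bj_*\Z_p(b)$ is the generator of the summand indexed by $I$. Take a further cup product with the Kummer classes of units $u_1,\dots,u_{e-b}$ on an open subset of $Y_C$. This gives a local section $s$ of $\HH^0(\mathcal F_b)$ with
\[
r_b(s)=\bigwedge_{a\in I}\dlog t_a\wedge\dlog u_1\wedge\dots\wedge\dlog u_{e-b}\in W_b .
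\]
The image of $s$ in $\HH^0(\mathcal G_b)$ is $\dlog u_1\wedge\dots\wedge\dlog u_{e-b}$, placed in the summand indexed by $I$. With compatible sign conventions, this is the residue of $r_b(s)$.

These images generate $\HH^0(\mathcal G_b)$. Hence the sections $s$ together with $\HH^0(\mathcal F_{b-1})$ generate $\HH^0(\mathcal F_b)$. It follows that $r_b$ lands in $W_b$ and induces an isomorphism $\HH^0(\mathcal G_b)\to W_b/W_{b-1}$. The five lemma now gives ($*$).

We obtain a $G$-equivariant triangle
\[
\tau_{\leq-1}\mathcal F\to\mathcal F\to\omega_{Y_C}(E),
\]
and we let $\gamma$ be the map induced on $H^i$ by the second arrow. By \eqref{eq:ses}, the complex $\tau_{\leq-1}\mathcal F$ is an iterated extension of the $\tau_{\leq-1}\mathcal G_b$. By \eqref{eq:Gb}, it is thus an iterated extension of shifts of sheaves $\Omega^a_{E_{I,C}}(k)$ with $k\geq1$. All cohomology groups of $\tau_{\leq-1}\mathcal F$ are therefore finite over $A_C$ and lie in $\MM_{\geq1}$. Both assertions follow from the long exact sequence of the triangle.
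\end{proof}

\section{Splittings for affinoid algebras}\label{sec:splittings}

We now prove the results stated in the introduction. Recall that $\sigma(M)\subseteq M$ consists of the values at $1$ of the continuous $A$-linear maps $A_\infty\to M$. Any $A$-linear map $M\to M'$ of finite modules is continuous, and hence maps $\sigma(M)$ into $\sigma(M')$.

\subsection{Construction of functionals}

\begin{theorem}\label{thm:functionals}
Let $A$ be a reduced affinoid $K$-algebra, $Y$ a regular scheme projective over $A$, and $E\subseteq Y$ a simple normal crossing divisor. Let $M=H^i(Y,\omega_Y(E))$ for some $i\geq0$. Then $\sigma(M)=M$.
\end{theorem}
\begin{proof}
We may assume that $Y$ is connected, and we use the notation of Section \ref{sec:perverse}. Choose a morphism $N\to\mathcal D[i]$ in $D^b_c(S,\Z_p)$ which after inverting $p$ is isomorphic to
\[
({}^{\mathfrak p}\tau_{\leq i}(\mathcal D\otimes\Q))[i]\to(\mathcal D\otimes\Q)[i].
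\]
Let $\Sigma\subseteq M_C$ be the image of the composite
\[
\beta\colon H^0\RR_\Q(N)\to H^i\RR_\Q(\mathcal D)\xrightarrow{\ \gamma\ }M_C .
\]
We claim:
\begin{itemize}
\item[(a)] The quotient $M_C/\Sigma$ lies in $\MM_{\geq1}$.
\item[(b)] Every element of $\Sigma$ is the value at $1$ of a continuous $A_C$-linear map $A_\infty\to M_C$.
\end{itemize}

After inverting $p$, the cone of $N\to\mathcal D[i]$ is an iterated extension of complexes $Q[-k]$ with $Q\in\mathsf P$ and $k\geq1$. By Proposition \ref{prop:twists}, the first map in the definition of $\beta$ has cokernel in $\MM_{\geq1}$. So does the second, by Proposition \ref{prop:forms}. This proves (a).

The complex $N\otimes\Q$ is an iterated extension of complexes $Q[k]$ with $Q\in\mathsf P$ and $k\geq0$. It satisfies the support condition by Proposition \ref{prop:supports}. For $\xi\in H^0\RR(N)$, Proposition \ref{prop:extension} therefore yields a map
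\[
A_\infty^+\to H^0\RR(N)\to H^i\RR(\mathcal D)\to M_C,\qquad 1\mapsto p^c\beta(\xi).
\]
The last arrow has bounded image by Lemma \ref{lem:bounded} and Proposition \ref{prop:forms}. Inverting $p$ gives (b).

Suppose now that $\sigma(M)\neq M$. Then there are a maximal ideal $\mm$ and a surjection $\lambda\colon M\to A/\mm$ which kills $\sigma(M)$. Let $\ell\colon C\to K$ be continuous and $K$-linear. By (b), the map $\mathrm{id}\widehat\otimes\ell\colon M_C\to M$ sends $\Sigma$ into $\sigma(M)$. Hence $\mathrm{id}\otimes\ell$ kills $\lambda_C(\Sigma)\subseteq(A/\mm)\otimes_KC$.

As $K$ is discretely valued, the functionals $\ell$ separate the points of $C$. Thus $\lambda_C(\Sigma)=0$, and $(A/\mm)_C$ is a quotient of $M_C/\Sigma$ in $\MM$. This contradicts (a) and Lemma \ref{lem:twist}.
\end{proof}

\subsection{The canonical module}

Let $A$ be a normal affinoid domain of dimension $d$, let $U\subseteq X=\Spec A$ be the regular locus, and let $Z$ be its reduced complement. Choose a projective birational morphism $Y\to X$ from a regular scheme which is an isomorphism over $U$, such that the reduced preimage $E$ of $Z$ is a simple normal crossing divisor. Restriction to $U$ embeds $H^0(Y,\omega_Y(E))$ in $\omega_A$.

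The upper bound in the next theorem adapts the duality argument of \cite{Kov} and \cite[\S5]{pure}.

\begin{theorem}\label{thm:omega}
Let $A\to B$ be a continuous ring map to a perfectoid Tate ring, and let $\varphi\colon B\to\omega_A$ be $A$-linear. Then $\varphi(1)\in H^0(Y,\omega_Y(E))$. Moreover, $\sigma(\omega_A)=H^0(Y,\omega_Y(E))$.
\end{theorem}
\begin{proof}
The second assertion follows from the first and Theorem \ref{thm:functionals}. For a proper $X$-scheme $V$, let $R\Gamma_v(V)\in D(A)$ be the cohomology of the structure sheaf on the $v$-site of $V^\an$ (\cite{Sch17}). By Lemma \ref{lem:excision} below we have morphisms in $D(A)$
\begin{align*}
R\Gamma(Y,\OO_Y(-E))&\to\fib(R\Gamma_v(Y)\to R\Gamma_v(E))\\
&\cong\fib(R\Gamma_v(X)\to R\Gamma_v(Z))\to R\Gamma_v(X)\to B .
\end{align*}
The last one is pullback to $\Spa(B,B^\circ)$, on which the structure sheaf is acyclic. The map $H^0_v(X)\to H^0_v(Y)$ is injective, because $Y^\an\to X^\an$ is a $v$-cover. Hence on $H^0$ the composite is the restriction of $A\to B$ to the ideal of $Z$.

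Let $\omega_A^\bullet$ be the dualizing complex, normalized so that its lowest cohomology is $\omega_A$ in degree $-d$. Composing with $\varphi$ and with $\omega_A\to\omega_A^\bullet[-d]$, we get an element of
\[
\Hom_A\bigl(R\Gamma(Y,\OO_Y(-E)),\omega_A^\bullet[-d]\bigr)=H^0(Y,\omega_Y(E)),
\]
where the equality is Grothendieck duality. By the description on $H^0$, its restriction to $U$ is $\varphi(1)$.
\end{proof}

We used the following standard excision property, whose proof we include.

\begin{lemma}\label{lem:excision}
The natural map $R\Gamma_v(X)\to R\Gamma_v(Y)\times_{R\Gamma_v(E)}R\Gamma_v(Z)$ is an isomorphism.
\end{lemma}
\begin{proof}
We regard all spaces as $v$-sheaves and show that $X$ is the homotopy pushout of $Y\leftarrow E\to Z$. This can be checked after pullback along the $v$-cover $Y\to X$. The map $Y\sqcup(E\times_ZE)\to Y\times_XY$, given by the diagonal on $Y$, is finite and surjective. So $Y\times_XY$ is the union of two subsheaves, whose intersection is the diagonal of $E$. Thus the left square of
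\[
\begin{array}{ccccc}
E&\longrightarrow&E\times_ZE&\longrightarrow&E\\
\downarrow&&\downarrow&&\downarrow\\
Y&\longrightarrow&Y\times_XY&\longrightarrow&Y
\end{array}
\]
is a homotopy pushout. The horizontal composites are identities, so the right square is one as well. The right square is the required pullback.
\end{proof}

To pass to index one covers we need one more lemma.

\begin{lemma}\label{lem:cover}
Let $A\subseteq A'$ be a finite extension of normal affinoid domains which is \'etale over $U$. If $A$ is sousperfectoid, then there is a continuous ring map $A'\to B'$ to a perfectoid Tate ring which has an $A'$-linear retraction.
\end{lemma}
\begin{proof}
Let $A\to B$ be a map to a perfectoid Tate ring with continuous retraction $\varphi$, and put $X'=\Spec A'$. The ring $B^\circ\otimes_{A^\circ}A'^\circ$ is integral over $B^\circ$. By \cite[Theorem 10.11, Corollary 8.14]{BS}, its $p$-completion admits an initial map to a perfectoid ring. Inverting $p$, we get a perfectoid Tate ring $B'$ whose adic spectrum represents $\Spa(B,B^\circ)\times_{X^\an}X'^\an$ on perfectoid spaces.

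Let $V\subseteq X^\an$ be a rational subset contained in $U^\an$. Let $A_V$, $A'_V$, $B_V$ and $B'_V$ be the rings of functions on $V$ and on its preimages. Then $B_V=B\widehat\otimes_AA_V$, so $\varphi$ induces a retraction $B_V\to A_V$. Since $A_V\to A'_V$ is finite \'etale, the ring $B_V\otimes_{A_V}A'_V$ is perfectoid and hence equals $B'_V$. We obtain $A'$-linear maps
\[
B'\to B_V\otimes_{A_V}A'_V\to A'_V,
\]
which send $1$ to $1$ and are compatible with shrinking $V$. They glue to a map from $B'$ to the ring of analytic functions on the preimage of $U^\an$ in $X'^\an$. The complement of this preimage has codimension at least $2$ in the normal space $X'^\an$. By the extension theorem \cite[Theorem 1.6]{Lut}, this ring of functions is $A'$.
\end{proof}

\subsection{Main theorem}

Let $A$ be a normal affinoid domain with fraction field $L$. For a divisorial valuation $v$ over $X$ and a rational pluricanonical form $\theta$, we write $v(\theta)$ for the order of $\theta$ along the corresponding divisor on a regular model.

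Let $\theta\neq0$ be a rational $q$-canonical form. Write $\theta=u\eta_0^{\otimes q}$ with $u\in L$ and $\eta_0$ a rational top form. Choose a field $L'=L(u^{1/q})$, let $A'$ be the normalization of $A$ in $L'$, and put $\eta=u^{1/q}\eta_0$. We call $(A',\eta)$ a \emph{root cover} of $\theta$. A divisorial valuation $v'$ over $\Spec A'$ lies above a divisorial valuation $v$ over $X$, and every $v$ arises in this way. If $\varepsilon$ is the ramification index, then the Hurwitz formula reads
\begin{equation}\label{eq:hurwitz}
v'(\eta)+1=\varepsilon\Bigl(\frac{v(\theta)}q+1\Bigr),
\end{equation}
see \cite[\S2.3]{Kol}.

\begin{theorem}\label{thm:lc-implies}
Let $A$ be a normal affinoid $K$-algebra of log canonical type. Then $A\to A_\infty$ has a continuous $A$-linear retraction.
\end{theorem}
\begin{proof}
We may assume that $A$ is a domain. It suffices to show that the ideal $\sigma(A)$ lies in no maximal ideal $\mm$. Choose an effective $\Delta$ such that $(\Spec A_\mm,\Delta)$ is log canonical. For suitable $q\geq1$ there is a rational $q$-canonical form $\theta$ with divisor $-q\Delta$ on $\Spec A_\mm$. The discrepancy of a divisorial valuation $v$ over $\Spec A_\mm$ is then $v(\theta)/q$, so $v(\theta)/q\geq-1$.

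Let $(A',\eta)$ be a root cover of $\theta$. Choose a projective resolution $Y\to\Spec A'$ on which the divisor of $\eta$ has simple normal crossing support, and let $E$ be the reduced divisor of poles of $\eta$. Put $M=H^0(Y,\omega_Y(E))$. By \eqref{eq:hurwitz}, the form $\eta$ has at most simple poles over $\Spec A_\mm$. Hence $\eta\in M_\mm$. Consider the $A$-linear map
\[
\lambda\colon M\to L,\qquad\alpha\mapsto\frac1{[L':L]}\Tr_{L'/L}(\alpha/\eta).
\]
Its localization at $\mm$ sends $\eta$ to $1$.

We claim that $\lambda(M)\subseteq A_\mm$. Let $D$ be a prime divisor of $\Spec A_\mm$, with coefficient $\delta\in[0,1]$ in $\Delta$. Let $D'$ be a prime divisor of $\Spec A'$ above $D$, with valuation $v'$ and ramification index $\varepsilon$. By \eqref{eq:hurwitz} we have
\[
v'(\eta)=\varepsilon(1-\delta)-1 .
\]
If $\delta=1$, then $v'(\alpha/\eta)\geq0$ for all $\alpha\in M$. If $\delta<1$, then the integer $v'(\eta)$ lies between $0$ and $\varepsilon-1$. So the strict transform of $D'$ is not a component of $E$, and $v'(\alpha/\eta)\geq1-\varepsilon$. The ramification is tame, so in both cases $\alpha/\eta$ lies in the inverse different above $D$. Its trace is therefore regular along $D$. The claim follows because $A_\mm$ is normal.

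Choose $a\in A\setminus\mm$ with $a\lambda(M)\subseteq A$. Then $a\lambda(M)\not\subseteq\mm$. By Theorem \ref{thm:functionals}, we have $a\lambda(M)=a\lambda(\sigma(M))\subseteq\sigma(A)$.
\end{proof}

\begin{theorem}\label{thm:converse}
A normal $\Q$-Gorenstein sousperfectoid affinoid $K$-algebra $A$ is log canonical.
\end{theorem}
\begin{proof}
Rational localizations of $A$ are sousperfectoid (\cite[Proposition 6.3.3]{SW}). They are flat over $A$ and have the same completed local rings at closed points, so log canonicity can be checked on a rational cover. We may therefore assume that $A$ is a domain and that some reflexive power $\omega_A^{[q]}$ is free, with generator $\theta$.

Let $(A',\eta)$ be a root cover of $\theta$. Locally on $U$, the form $\theta$ is a unit times the $q$-th power of a generator of $\omega_U$. Hence $A\to A'$ is \'etale over $U$, and $\eta$ generates $\omega_{A'}$. Lemma \ref{lem:cover} provides a retraction $\varphi'\colon B'\to A'$ from a perfectoid Tate ring. We apply Theorem \ref{thm:omega} to the map $B'\to\omega_{A'}$, $b\mapsto\varphi'(b)\eta$. It shows that on a resolution of $\Spec A'$, the form $\eta$ has at most simple poles along a simple normal crossing divisor.

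Logarithmic forms remain logarithmic under pullback, so $v'(\eta)\geq-1$ for every divisorial valuation $v'$ over $\Spec A'$. By \eqref{eq:hurwitz}, all discrepancies $v(\theta)/q$ of $X$ are at least $-1$.
\end{proof}

We end with some consequences. The first is immediate, because log canonicity depends only on completed local rings.

\begin{corollary}
Whether a normal $\Q$-Gorenstein affinoid $K$-algebra is sousperfectoid depends only on its completed local rings at maximal ideals. In particular, this can be checked on any cover by affinoid open subsets.
\end{corollary}

\begin{corollary}\label{cor:integral}
Let $R$ be a flat $\OO_K$-algebra, topologically of finite type, such that $A=R[1/p]$ is normal and $\Q$-Gorenstein. Then $A$ is log canonical if and only if there are an integral perfectoid $R$-algebra $P$ and an $R$-linear map $P\to R$ sending $1$ to a power of $p$.
\end{corollary}
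\begin{proof}
If $A$ is log canonical, let $\varphi\colon A_\infty\to A$ be a continuous retraction. The ring $P=A_\infty^\circ$ is bounded and integral perfectoid, and $p^c\varphi$ maps it into $R$ for large $c$. Conversely, $P[1/p]$ is a perfectoid Tate ring, and a map $P\to R$ as in the statement yields a continuous retraction $P[1/p]\to A$. For the passage between the two notions of perfectoid ring, see \cite[Lemmas 3.20 and 3.21]{BMS}.
\end{proof}

\begin{example}
Let $n\geq3$ and $a_1,\dots,a_n\geq2$. The normal hypersurface
\[
K\langle x_1,\dots,x_n\rangle/(x_1^{a_1}+\dots+x_n^{a_n})
\]
is log canonical, and hence sousperfectoid, precisely when $\sum_i1/a_i\geq1$. This includes the primes $p$ dividing the exponents. Likewise, the affinoid cone over a smooth plane curve is sousperfectoid precisely when the degree is at most $3$, whatever the reduction of the curve.
\end{example}

\end{document}
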